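\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\St}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\So}{\mathring S}
\newcommand{\dd}{\mathrm d}
\newcommand{\TV}{\mathrm d_{\mathrm{TV}}}
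\newcommand{\op}{\mathrm{op}}

\title{\scshape The law of entire eigenvectors\\ of generalized Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the joint law of all coordinates of any fixed number of eigenvectors of a real generalized Wigner matrix, at arbitrary indices. In general this law is not asymptotically Haar. It is Haar measure multiplied by the exponential of an explicit quartic polynomial, which depends only on the variance profile and the energies. The approximation holds in total variation, with a polynomial rate, for smooth entries. For arbitrary entries it holds after adding polynomially small noise to each coordinate. We deduce a necessary and sufficient condition for Haar behavior, joint normality of any $o(N)$ projections, and a coupling of all coordinates with independent Gaussians.
\end{abstract}

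\section{Introduction and main results}

Porter and Thomas \cite{PT} proposed to treat a wave function of a complex quantum system as a uniformly random unit vector. This is exact for the Gaussian Orthogonal Ensemble $\mathrm{GOE}_N$, the symmetric matrix with independent centered Gaussian entries of variance $(1+\delta_{ij})/N$, whose eigenbasis is Haar distributed. Every question about its eigenvectors is thus a question about Haar measure. For instance, any $o(N)$ rescaled coordinates of finitely many eigenvectors are close in total variation to independent Gaussians \cite{DF,JM,Ste}.

For matrices without rotational invariance, the Haar prediction has been tested one statistic at a time. Normality of finitely many projections was proved under moment matching in \cite{KY,TV12}, and by dynamical methods in \cite{BY,MY}. Fluctuations of quadratic forms were obtained for Wigner matrices in \cite{CES,BC}. The Gumbel law for the largest entry was proved at the edge in \cite{BBS} and at fixed energy in \cite{Osm}. Benigni and Lopatto \cite{BL26} treated generalized Wigner matrices at all indices. They identified the extremal process for subexponential entries. For smooth entries they proved joint normality of $N^{1/4-\varepsilon}$ coordinates of an eigenvector, for smooth test functions and in Kolmogorov distance.

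On the other hand, Adhikari, Dubova, Xu and Yin \cite{ADXY} observed that the covariances of full-rank quadratic forms of eigenvectors feel the variance profile. Similar corrections are familiar in the physics of disordered metals \cite{Mir}. Haar measure therefore cannot be the whole answer, and one is led to ask for the law of the eigenvector itself. This paper finds that law.

\subsection{Main results}

\begin{definition}\label{def:W}
A \emph{generalized Wigner matrix} is a real symmetric $N\times N$ matrix $W$ whose entries $(w_{ij})_{i\le j}$ are independent and centered, with variances $s_{ij}$ satisfying
\[
\sum_j s_{ij}=1,\qquad \frac{c_0}{N}\le s_{ij}\le \frac{C_0}{N},
\]
and with $\E|\sqrt Nw_{ij}|^q\le C_q$ for all $q$. It is \emph{smooth} if $\sqrt Nw_{ij}$ has a density proportional to $e^{-\mathcal V_{ij}}$, where $|\mathcal V_{ij}^{(q)}(x)|\le C_q(1+|x|)^{C_q}$ for all $q$.
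\end{definition}

These are the classes used in \cite{BL26}. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $W$ and $u_1,\dots,u_N$ orthonormal eigenvectors, multiplied by independent uniform signs. Throughout, $p$ is fixed and $k_1,\dots,k_p$ are arbitrary distinct indices, which may depend on $N$. We study
\[
V=V(W)=(v_1,\dots,v_p)=\sqrt N\,(u_{k_1},\dots,u_{k_p})\in\St:=\{V\in\R^{N\times p}:V^\top V=NI\}.
\]
Let $\sigma$ be the Haar probability measure on $\St$, and let $\cG$ be an $N\times p$ matrix of independent standard Gaussians. Define the quantiles $\gamma_k\in[-2,2]$ of the semicircle law by $N\rho_{\rm sc}([-2,\gamma_k])=k$, and put $E_a=\gamma_{k_a}$.

The limit is built from the Poisson kernel of the Chebyshev polynomials of the second kind,
\begin{equation}\label{eq:mehler}
\cM(x,y;s)=\sum_{n\ge0}s^nU_n\Big(\frac x2\Big)U_n\Big(\frac y2\Big)=\frac{1-s^2}{(1-s^2)^2-s(1+s^2)xy+s^2(x^2+y^2)}.
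\end{equation}
For $x,y\in[-2,2]$ the denominator is at least $(1-|s|)^4$. Let $S=(s_{ij})$ and $\So=(s_{ij}-\frac1N)$, so that $\|\So\|_\op\le1-c_0$. Products of vectors are taken entrywise.

\begin{definition}\label{def:mu}
Set
\[
K_{ab}=I-\cM(E_a,E_b;\So)^{-1},\qquad \cH(V)=\frac14\sum_{a,b=1}^p\langle v_av_b,K_{ab}(v_av_b)\rangle .
\]
Let $\mu$ be the probability measure $\cZ^{-1}e^{\cH}\mathbf 1_\Omega\,\sigma$ on $\St$, where $\Omega=\{\cH\le(\log N)^{\log\log N}\}$.
\end{definition}

The cutoff only excludes a large deviation region. We will see that $\cZ=(1+o(1))\prod_{a\le b}\det(I-K_{ab})^{-1/2}$, which is of order one. For a single eigenvector at energy $E$, the density is thus asymptotically
\[
\det(I-K)^{1/2}\exp\Big(\frac14\sum_{i,j}K_{ij}\,v(i)^2v(j)^2\Big),\qquad K=\So^2+E^2\,\So\,\frac{I-\So}{I+\So}.
\]

\begin{theorem}\label{thm:smooth}
Let $W$ be a smooth generalized Wigner matrix. For large $N$, uniformly in $k_1,\dots,k_p$,
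\[
\TV(V(W),\mu)\le N^{-1/25}.
\]
\end{theorem}

If the entries are discrete then so is $V$, and some regularization is necessary. A small amount is enough.

\begin{theorem}\label{thm:general}
Let $W$ be any generalized Wigner matrix and let $\mathfrak c=10^{-4}/p$. Let $V_\mu$ have law $\mu$, and let $\cG$ be independent of $V(W)$ and $V_\mu$. There is $c>0$ such that for large $N$, uniformly in $k_1,\dots,k_p$,
\[
\TV\big(V(W)+N^{-\mathfrak c}\cG,\;V_\mu+N^{-\mathfrak c}\cG\big)\le N^{-c}.
\]
\end{theorem}

So entire eigenvectors forget all moments of the entries beyond the second, and they remember the variances only through the matrices $K_{ab}$. To our knowledge, no total variation approximation of an entire eigenvector has appeared for these ensembles. The first corollary says exactly when the Porter--Thomas picture is correct.

\begin{corollary}\label{cor:haar}
Let $W$ be smooth. The law of $V(W)$ and $\sigma$ are mutually contiguous. Moreover,
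\[
\TV(V(W),\sigma)\to0\quad\text{if and only if}\quad \max_{a,b}\Tr K_{ab}^2\to0 .
\]
The condition $\sum_{i,j}(s_{ij}-\frac1N)^2\to0$ is sufficient for this, and it is also necessary if $\max_a|E_a|\ge\frac12$.
\end{corollary}

The deviation from Haar measure is invisible in any subspace of dimension $o(N)$.

\begin{corollary}\label{cor:DF}
Let $W$ be smooth and let $O$ be a deterministic $N\times R$ matrix with orthonormal columns. If $R=o(N)$, then $\TV(O^\top V(W),O^\top\cG)\to0$.
\end{corollary}

This replaces the range $N^{1/4-\varepsilon}$ of \cite{BL26} by the range that is optimal even for the GOE.

\begin{corollary}\label{cor:coupling}
For any generalized Wigner matrix there are $c>0$ and a coupling of $V(W)$ with $\cG$ such that $\max_{i,a}|V_{ia}-\cG_{ia}|\le N^{-c}$ with probability at least $1-N^{-c}$.
\end{corollary}

Here are two illustrations, both valid without smoothness.

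\begin{itemize}
\item \textbf{Extreme entries.} By Corollary \ref{cor:coupling}, the extremal processes of $v_1,\dots,v_p$ have the same joint limit as for independent Gaussian vectors. This gives the Poisson and Gumbel limits of \cite{BL26} without subexponential decay, together with independence across eigenvectors.
\item \textbf{Two communities.} Let $s_{ij}=(1+s\epsilon_i\epsilon_j)/N$, where $|s|<1$, $\epsilon_i=\pm1$ and $\sum\epsilon_i=0$. Take $p=1$ and $E_1\to E$. Then $\cH$ is a multiple of the square of $(2N)^{-1/2}\sum_i\epsilon_iv(i)^2$. This statistic is asymptotically standard normal under $\sigma$, and the noise in Theorem \ref{thm:general} changes it by $o(1)$. For $W$ it is therefore asymptotically normal with variance
\[
\cM(E,E;s)=\frac{1+s}{(1-s)\big((1+s)^2-sE^2\big)}.
\]
\end{itemize}

We treat only real symmetric matrices and fixed $p$, and our exponents are not optimized. In particular, we do not recover the results of \cite{BL26} for growing $p$, or their rate $N^{-1/2+\varepsilon}$ for finitely many projections.

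\subsection{Sketch of the proof}

We first consider $H=D+\sqrt t\,\mathrm{GOE}_N$ with $t=N^{-\theta}$. Given $D$, the density of $V$ is an explicit Gibbs weight times an expected determinant. Formulas of this kind were used at fixed energy by Osman \cite{Osm} and by Fyodorov, Shcherbina and Shcherbina \cite{FSS}, who evaluate the determinant by supersymmetry. At a fixed index the determinant comes with a constraint on the signature, and we do not evaluate it. We show instead that \emph{any} Gaussian average of a spectral function that is not too small is insensitive to the fine structure of the initial spectrum. The determinant then drops out.

Next we average over $D$. We compute the logarithmic gradient of the averaged density by cumulant expansions \cite{KKP}. The resulting equations close, involve only the variances, and give $\nabla\cH$. To pass from gradients to total variation, we realize $\mu$ approximately as a Lipschitz image of $\sigma$ and apply a logarithmic Sobolev inequality. The map is built from a flow, as in the approximate transport method of \cite{BFG}. This occupies Section \ref{sec:divisible}.

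In Section \ref{sec:proofs} we remove the Gaussian component. For smooth entries we use the reverse heat flow. For general entries we use Lindeberg replacement with the gap cutoff of \cite{TV11}. The obstacle is that changing one entry moves $V$ by more than the noise. We overcome it by an integration by parts in the spirit of Malliavin calculus, started from the rows where $V$ happens to be small.

\medskip\noindent\emph{Notation.} We write $\|\cdot\|$ for the Euclidean or Hilbert--Schmidt norm, and $\|\cdot\|_\infty$ for the largest entry in absolute value. The $i$th row of $V$, viewed as a column vector, is $V_i\in\R^p$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $N^{-A}$ for every $A$ and large $N$. We often use that $\|g(A)-g(A')\|\le\mathrm{Lip}(g)\|A-A'\|$ for symmetric matrices.

\section{Analysis of Gaussian divisible matrices}\label{sec:divisible}

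A nondecreasing sequence $(x_i)_{i\le N}$ is \emph{$L$-rigid} if $|x_i-\gamma_i|\le LN^{-2/3}\min(i,N+1-i)^{-1/3}$ for all $i$. We begin with the a priori estimates.

\begin{lemma}\label{lem:input}
Let $H$ be a generalized Wigner matrix and $0<\delta<\frac1{100}$. The following hold w.o.p.
\begin{enumerate}
\item[(i)] Every symmetric $H'$ with $\sum_{i,j}|H'_{ij}-H_{ij}|\le N^{-1/4}$ has an $N^\delta$-rigid spectrum and satisfies $\|(H'-E-\mathrm i/N)^{-1}\|_\infty\le N^\delta$ for all $E\in\R$.
\item[(ii)] $|g(H)_{ii}-\int g\,\dd\rho_{\rm sc}|\le N^{-1/2+\delta}\|g\|_{C^2}$ for all $i$ and $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H'=H$, part (i) follows from rigidity and the local semicircle law \cite{EYY,EKYY}. The local law and the Helffer--Sj\"ostrand formula give (ii). Start from a smaller $\delta$. A resolvent expansion extends the resolvent bound to every $H'$. That bound implies $u_k(i)^2\le N^{\delta-1}$, so eigenvalues move by at most $N^{\delta-5/4}$ between $H$ and $H'$.
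\end{proof}

In this section $\theta>0$ is small and fixed, $t=N^{-\theta}$, and
\[
H=D+\sqrt t\,G,\qquad D=\sqrt{1-t}\,H_0,
\]
where $H_0$ is a generalized Wigner matrix and $G\sim\mathrm{GOE}_N$ is independent of it. We assume that $s^0_{ij}=\E D_{ij}^2$ is related to the profile defining $\mu$ by
\begin{equation}\label{eq:profile}
s_{ij}=s_{ij}^0+t/N+O(N^{-2}+\delta_{ij}N^{-1}).
\end{equation}
We write $x\lesssim y$ if $|x|\le t^{-C}y$ for large $N$. The exponent $C$ in $t^{-C}$ may change from line to line but never depends on $\theta$.

\begin{theorem}\label{thm:divisible}
We have $\TV(V(H),\mu)\lesssim N^{-1/24}$.
\end{theorem}

We condition each entry on $|D_{ij}|\le N^{-1/2}t^{-1}$, which changes the law and the moments by $O(N^{-A})$ for every $A$.

\begin{definition}
A deterministic matrix $D$ is \emph{regular} if $(1-t)^{-1/2}D$ has a $t^{-1}$-rigid spectrum and satisfies Lemma \ref{lem:input}(ii) with $\delta=2\theta$, and if $D+\sqrt tG$ has a $t^{-1}$-rigid spectrum with probability at least $1-1/N$.
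\end{definition}

By Lemma \ref{lem:input} and Markov's inequality, w.o.p.\ $D$ is regular and remains so when any one entry is replaced by any $x$ with $|x|\le N^{-1/2}t^{-1}$.

Let $\Gamma=\diag(E_1,\dots,E_p)$ and $B_*=(1-t)\Gamma$. For $V\in\St$, let $D_V$ be the compression of $D$ to the orthogonal complement of the columns of $V$, and set
\begin{equation}\label{eq:energy}
B=\frac1NV^\top DV,\qquad \cE(D,V)=\frac1{2t}\|DV\|^2-\frac N{4t}\|B+\Gamma\|^2 .
\end{equation}
Our reference measure is the probability measure $\pi_D(\dd V)=\pi(D,V)\sigma(\dd V)$ with $\pi(D,V)=e^{-\cE(D,V)}/\mathsf Z(D)$.

\subsection{Decomposition of the conditional law}

Fix a regular $D$. Let $\nu_D$ be the law of $V(D+\sqrt tG)$, conditioned on the spectrum being $t^{-2}$-rigid. Call a real function $T(D,V)$ an \emph{invariant statistic} if it is $1$-Lipschitz in $D$ and $T(ODO^\top,OV)=T(D,V)$ for all orthogonal $O$.

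\begin{lemma}\label{lem:conc}
For every invariant statistic $T$ there is a number $m_T$ such that
\begin{equation}\label{eq:conc}
\nu_D\big(|T(D,V)-m_T|>x\big)\le\exp(t^{-C}-cNx^2),\qquad x>0.
\end{equation}
For $T=B_{ab}$ we may take $m_T=(B_*)_{ab}$.
\end{lemma}

\begin{proof}
Let $\hat D\sim\sqrt{1-t}\,\mathrm{GOE}_N$ and $\hat H=\hat D+\sqrt tG$. Then $\hat D=(1-t)\hat H+\sqrt{t(1-t)}\,\hat G$, where $\hat H,\hat G$ are independent GOE matrices. Rotating to the eigenbasis of $\hat H$ shows that $T(\hat D,V(\hat H))$ has the law of
\[
T\Big((1-t)\diag(\lambda_i(\hat H))+\sqrt{t(1-t)}\,\hat G,\ \sqrt N(e_{k_1},\dots,e_{k_p})\Big).
\]
This is a Lipschitz function of $(\hat H,\hat G)$. If $m_T$ is its mean, Gaussian concentration gives $\E e^{cN(T-m_T)^2}\le C$. Hence the same bound, with $2C$, holds conditionally on some value of $\hat D$ for which $(1-t)^{-1/2}\hat D$ is $t^{-1}$-rigid.

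By invariance we may assume that this $\hat D$ has the same ordered eigenbasis as $D$. Rigidity then gives $\|D-\hat D\|\lesssim N^{-1/2}$. For any function $0\le F\le1$, the Cauchy--Schwarz inequality for a Gaussian shift reads
\begin{equation}\label{eq:shift}
\big(\E F(D+\sqrt tG)\big)^2\le \exp\Big(\frac N{2t}\|D-\hat D\|^2\Big)\,\E F(\hat D+\sqrt tG).
\end{equation}
This yields \eqref{eq:conc}, since a change of $T$ or $m_T$ by $\lesssim N^{-1/2}$ is absorbed in the constants. For $T=B_{ab}$ the mean is $(1-t)\delta_{ab}\E\lambda_{k_a}(\hat H)=(B_*)_{ab}+O(N^{-1/2})$.
\end{proof}

Let $G'$ be an $(N-p)\times(N-p)$ principal submatrix of $G$.

\begin{lemma}\label{lem:KR}
There is a function $F$ of the spectrum of a symmetric $(N-p)\times(N-p)$ matrix, with values in $[0,1]$, such that $\Psi(A)=\E F(A+\sqrt tG')$ satisfies $\Psi(D_V)\ge\exp(-t^{-C})$ for all $V\in\St$, and
\[
\nu_D(\dd V)\propto e^{r(V)}\Psi(D_V)\,\pi_D(\dd V),\qquad r(V)\lesssim N^{1/3}\|B-B_*\|.
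\]
\end{lemma}

\begin{proof}
Write $H=N^{-1}V\Lambda V^\top+H_V$, where $\Lambda=\diag(\lambda_{k_a})$ and $H_V$ has eigenvalues $x_l$. The Jacobian of this change of variables is proportional to
\[
J(\Lambda,x)=\prod_{a<b}|\lambda_{k_a}-\lambda_{k_b}|\prod_{a,l}|\lambda_{k_a}-x_l| .
\]
Let $\mathcal D$ be the set of $(\Lambda,x)$ whose increasing rearrangement is $t^{-2}$-rigid and has $\lambda_{k_a}$ in position $k_a$. The density of $H$ is proportional to $\exp(-\frac N{4t}\|H-D\|^2)$. Expanding in blocks, we have up to an additive constant
\[
\frac N{4t}\|H-D\|^2=\cE(D,V)+\frac N{4t}\|H_V-D_V\|^2+\frac N{4t}\|\Lambda-B_*\|^2-\frac N{2t}\Tr(\Lambda-\Gamma)(B-B_*).
\]
On $\mathcal D$ the last term is $\lesssim N^{1/3}\|B-B_*\|$. This proves the formula for $\nu_D$ with
\[
F(x)\propto\int \mathbf 1_{\mathcal D}\,J(\Lambda,x)\,e^{-\frac N{4t}\|\Lambda-B_*\|^2}\dd\Lambda .
\]

On $\mathcal D$, the counting function of $x$ is within $t^{-C}$ of that of $N\rho_{\rm sc}$. Integration by parts gives, for $\lambda=\lambda_{k_a}$,
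\[
\sum_l\log\max(|\lambda-x_l|,N^{-5})=N\Big(\frac{\lambda^2}4-\frac12\Big)+O(t^{-C}).
\]
The function $\lambda^2/4-(\lambda-(1-t)E_a)^2/4t$ is stationary at $E_a$, and $\lambda_{k_a}-E_a\lesssim N^{-2/3}$. So we can normalize the integrand in such a way that $F\le1$, and that the integrand is at least $\exp(-t^{-C})$ at those points of $\mathcal D$ where all gaps are at least $N^{-5}$.

For fixed $V$, the matrix $D_V+\sqrt tG'$ is distributed as a compression of $D+\sqrt tG$. Its spectrum therefore interlaces a $t^{-1}$-rigid sequence with probability at least $1-1/N$. Its diagonal entries are independent with densities at most $\sqrt{N/t}$. By Minami's estimate \cite{Min}, an interval of length $h$ contains two of its eigenvalues with probability at most $CN^3h^2/t$. So with probability at least $\frac12$ the interlacing holds and all gaps exceed $N^{-4}$. For such a spectrum, placing each $\lambda_{k_a}$ next to the appropriate $x_l$ produces a set of $\Lambda$ of volume $N^{-5p}$ on which the lower bound applies.
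\end{proof}

The next lemma is the reason that the precise form of $F$ is irrelevant.

\begin{lemma}\label{lem:smoothing}
Let $A=\diag(a_i)$ satisfy $\Psi(A)\ge\exp(-t^{-C})$, and let $Y_i=\partial_{a_i}\log\Psi(A)$. Then
\[
\sum_iY_i^2\lesssim N,\qquad Y_i-Y_j=(a_i-a_j)\kappa_{ij}\quad\text{with}\quad\sum_{i<j}\kappa_{ij}^2\lesssim N^2 .
\]
\end{lemma}

\begin{proof}
Let $g_{ij}$ be the standardized entries of $G'$, and let $\tilde\E$ be the expectation tilted by the density $F(A+\sqrt tG')/\Psi(A)\le\exp(t^{-C})$. Gaussian integration by parts gives $Y_i=\sqrt{N/2t}\,\tilde\E g_{ii}$. It also shows that the second derivative of $\Psi$ in the direction $e_ie_j^\top+e_je_i^\top$ is $\frac Nt\Psi(A)\tilde\E(g_{ij}^2-1)$.

If $a_i\neq a_j$, a perturbation of size $x$ in that direction shifts $a_i$ and $a_j$ by $\pm x^2/(a_i-a_j)+O(x^4)$. Since $\Psi$ depends only on the spectrum, the claimed identity holds with $\kappa_{ij}=\frac N{2t}\tilde\E(g_{ij}^2-1)$. If $a_i=a_j$, it holds by symmetry.

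For a unit vector $(c_{ij})$, Jensen's inequality gives
\[
\tfrac14\tilde\E\sum c_{ij}(g_{ij}^2-1)\le t^{-C}+\log\E e^{\frac14\sum c_{ij}(g_{ij}^2-1)}\lesssim1 .
\]
Duality gives the bound on $\kappa$. The same argument with $\sum c_ig_{ii}$ bounds $Y$.
\end{proof}

\begin{proposition}\label{prop:quenched}
The bound \eqref{eq:conc} also holds for $\pi_D$, and $\TV(\nu_D,\pi_D)\lesssim N^{-1/24}$.
\end{proposition}

\begin{proof}
Let $\tilde\nu\propto e^{-r}\nu_D\propto\Psi(D_V)\pi_D$. By Lemma \ref{lem:conc}, $\nu_D(e^{2|r|})-1\lesssim N^{-1/6}$. Hence $\TV(\nu_D,\tilde\nu)\lesssim N^{-1/6}$, and \eqref{eq:conc} holds for $\tilde\nu$ by Cauchy--Schwarz. It then holds for $\pi_D\le\exp(t^{-C})\tilde\nu$.

Let $\eta=N^{-1/6}$, $\tau_l(x)=(1-|x/\eta-l|)_+$, and let $g_l$ be a primitive of $\tau_l$. Set $T_l=\Tr g_l(D)-\Tr g_l(D_V)$. With $\Pi=I-VV^\top/N$, the gradient of $T_l$ in $D$ is $\tau_l(D)-\Pi\tau_l(\Pi D\Pi)\Pi$. Its norm is at most $C/\eta$ on the convex set $\{\|D\|_\op\le3\}$. After composing with the projection onto this set, $\eta T_l/C$ is an invariant statistic. So there is a set $\cA\subset\St$, of probability at least $1-1/N$ under both $\tilde\nu$ and $\pi_D$, on which each $T_l$ with $|l|\le4/\eta$ varies by $\lesssim\eta^{-1}N^{-1/2}$. It suffices to prove
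\begin{equation}\label{eq:flat}
\log\Psi(D_{V'})-\log\Psi(D_V)\lesssim N^{-1/24},\qquad V,V'\in\cA.
\end{equation}

Let $d_i,a_i,a_i'$ be the eigenvalues of $D,D_V,D_{V'}$, and let $h=a'-a$. By interlacing, $a_i,a_i'\in[d_i,d_{i+p}]$, and by rigidity $\sum(d_{i+p}-d_i)^2\lesssim1/N$. Thus $\|h\|\lesssim N^{-1/2}$, and Taylor's formula gives
\[
\sum_i\tau_l(d_i)h_i\lesssim\eta^{-1}N^{-1/2}.
\]
By \eqref{eq:shift} in dimension $N-p$, Lemma \ref{lem:smoothing} applies along the whole segment from $a$ to $a'$. We bound $\langle h,Y\rangle$ at any point of it.

Consider the $O(1/\eta)$ values of $l$ for which some $\tau_l(d_i)$ is nonzero. Let $I_l=\{i\le N-p:|d_i-l\eta|\le2\eta\}$, and let $\bar Y_l$ be the average of $Y$ over $I_l$. Rigidity gives $|I_l|\ge cN\eta^{3/2}$. Therefore $\bar Y_l\lesssim\eta^{-3/4}$ and
\[
\sum_l\sum_{i\in I_l}(Y_i-\bar Y_l)^2=\sum_l\frac1{|I_l|}\sum_{i<j\in I_l}(Y_i-Y_j)^2\lesssim\frac{\eta^2N^2}{N\eta^{3/2}}=N\eta^{1/2}.
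\]
Since $\sum_l\tau_l=1$,
\[
\langle h,Y\rangle=\sum_{l,i}\tau_l(d_i)h_i(Y_i-\bar Y_l)+\sum_l\bar Y_l\sum_i\tau_l(d_i)h_i\lesssim\eta^{1/4}+\eta^{-11/4}N^{-1/2}.
\]
Both terms equal $N^{-1/24}$, which proves \eqref{eq:flat}.
\end{proof}

\subsection{Analysis of the reference measure}

We now show that polynomial statistics under $\pi_D$ fluctuate no more than for a Gaussian vector. Let $\xi_1,\dots,\xi_N$ be random vectors in $\R^d$, with $d$ fixed, and let $\Sigma$ be a $d\times d$ covariance matrix. For a monomial $P$, let $\mathring P$ be $P$ minus its mean under $\mathcal N(0,\Sigma)$. For deterministic weights $c$, consider
\begin{align}
&\frac1{\|c\|}\sum_jc_j\mathring P(\xi_j),&&\deg P\le3,\label{eq:single}\\
&\frac1{N^{m/2}\|c\|_\infty}\sum_{j_1,\dots,j_m}c_{j_1\dots j_m}\mathring P_1(\xi_{j_1})\cdots\mathring P_m(\xi_{j_m}),&&\deg P_r=2,\quad m\le3.\label{eq:multi}
\end{align}

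\begin{lemma}\label{lem:gauss}
Let $L\ge2$. Suppose that $(\xi_j)$ is a centered Gaussian vector whose covariance has operator norm at most $L$, and that $\|\E\xi_j\xi_j^\top-\Sigma\|\le LN^{-1/2}$. Then each of \eqref{eq:single} and \eqref{eq:multi} exceeds $L^Cx$ in absolute value with probability at most $Ce^{-cx^{1/3}}$.
\end{lemma}

\begin{proof}
By hypercontractivity it is enough to bound the $L^2$ norms by $L^C$. The mean of \eqref{eq:single} vanishes for odd degree and is at most $L$ otherwise. Its variance is bounded by the Poincar\'e inequality.

For \eqref{eq:multi} we use induction on $m$. Centering the factors exactly creates sums with fewer factors, whose weights grow by at most $L\sqrt N$ for each factor removed. For centered factors, every Wick pairing forms a single cycle because $m\le3$. So the mean of the unnormalized sum is at most $C\|c\|_\infty\|\mathrm{Cov}\,\xi\|^m\le C\|c\|_\infty(L\sqrt N)^m$. Each of the $dN$ partial derivatives is a sum of boundedly many products of a coordinate of $\xi$ with an $(m-1)$-fold sum. The Poincar\'e inequality again bounds the variance.
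\end{proof}

Define
\[
\bar B=\tfrac12(B+\Gamma),\qquad X=t^{-1}(DV-V\bar B)\in\R^{N\times p}.
\]

\begin{proposition}\label{prop:apriori}
Let $D$ be regular and $\xi_j=(V_j,X_j)$. There is $\Sigma\lesssim1$, not depending on $D$, whose $VV$ block is $I$ and whose $VX$ block is $-\Gamma/2$, such that \eqref{eq:single} and \eqref{eq:multi} are $\lesssim1$ w.o.p.\ under $\pi_D$. The estimate is uniform in $D$ and in the weights. In particular, $\xi_j\lesssim1$ w.o.p.
\end{proposition}

\begin{proof}
Let $q_a(x)=x^2-(2-t)E_ax+(1-t)E_a^2+t^2$. On $\St$ we have, up to an additive constant,
\[
\cE=\cE_0-\frac N{4t}\|B-B_*\|^2,\qquad\cE_0(V)=\frac1{2t}\sum_a\langle v_a,q_a(D)v_a\rangle .
\]
Let $\pi^0\propto e^{-\cE_0}\sigma$. The concentration of $B$ in Proposition \ref{prop:quenched} gives $\pi_D(\cA)\le e^{t^{-C}}\pi^0(\cA)+e^{-1/t}$ for every $\cA\subset\St$.

With $s=\sqrt{1-t}$ we have $t/q_a(sx)=\cM(x,E_a;s)$. In particular $q_a\ge ct^4$ on a $ct^4$-neighborhood of $[-2s,2s]$, which contains the spectrum of $D$. Let $Z\in\R^{N\times p}$ be Gaussian with density proportional to $e^{-\cE_0}$. Its columns are independent with covariances $t\,q_a(D)^{-1}$. Orthogonality of the $U_n$ in \eqref{eq:mehler} gives
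\[
\int\cM(x,E_a;s)\rho_{\rm sc}(\dd x)=1,\qquad\int sx\,\cM(x,E_a;s)\rho_{\rm sc}(\dd x)=(1-t)E_a .
\]
Set $X^0(Z)=t^{-1}(DZ-(1-\frac t2)Z\Gamma)$. By regularity of $D$, the vectors $(Z_j,X^0(Z)_j)$ satisfy the assumptions of Lemma \ref{lem:gauss} with $L=t^{-C}$ and a matrix $\Sigma$ as in the statement.

Write $Z=VT$ with $V\in\St$ and $T=(Z^\top Z/N)^{1/2}$. Lebesgue measure factorizes in $(V,T)$. So conditionally on $\|T-I\|\le N^{-11}$, the law of $V$ is at least $\pi^0/2$, and $\|Z-V\|\le N^{-10}$. We claim that this conditioning event has probability at least $\exp(-t^{-C})$.

Indeed, $T-I\lesssim N^{-1/2}$ with probability at least $\frac12$. By the pigeonhole principle there is a deterministic symmetric $T_0$, with $T_0-I\lesssim N^{-1/2}$, such that $\|T-T_0\|\le N^{-12}$ with probability at least $N^{-C}$. On that event $ZT_0^{-1}$ satisfies the conditioning. The eigenvalues of the covariance of $ZT_0^{-1}$ relative to that of $Z$ differ from $1$ by $\lesssim N^{-1/2}$. The likelihood ratio thus has second moment at most $\exp(t^{-C})$, and Cauchy--Schwarz proves the claim.

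Altogether,
\[
\pi_D(\cA)\le e^{t^{-C}}\,\Pb\big(\mathrm{dist}(Z,\cA)\le N^{-10}\big)+e^{-1/t}.
\]
Lemma \ref{lem:gauss}, with $x$ a large power of $1/t$, now gives the result for $(V_j,X^0(V)_j)$. Finally $X=X^0(V)-V(B-B_*)/2t$. So a centered monomial in $(V_j,X_j)$ is a bounded combination of centered monomials of the same degree in $(V_j,X^0_j)$, plus a constant $\lesssim N^{-1/2}$. The coefficients do not depend on $j$, and the bounds follow.
\end{proof}

\subsection{The gradient of the averaged density}

Let $\rho(V)=\E\,\pi(D,V)$, a smooth positive density on $\St$. We give $(D,V)$ the joint law $\Pb(\dd D)\pi_D(\dd V)$ and write $\langle\cdot\rangle$ for the conditional expectation given $V$. We write $x\approx y$ if $x-y\lesssim N^{-1}$ w.o.p. All quantities below are polynomially bounded, so bounds that hold w.o.p.\ pass to conditional expectations. Note that the weights in Proposition \ref{prop:apriori} may depend on $D$.

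Define the $p\times p$ matrices
\[
P_i=\sum_js_{ij}V_jV_j^\top,\qquad Q_i=\sum_js_{ij}V_jX_j^\top,\qquad R_i=\sum_js_{ij}X_jX_j^\top .
\]
Proposition \ref{prop:apriori} gives $P_i-I\lesssim N^{-1/2}$ and $Q_i+\Gamma/2\lesssim N^{-1/2}$ w.o.p. Let $\partial_{ij}$ be the derivative in $D_{ij}=D_{ji}$ at fixed $V$. For $i\ne j$,
\begin{equation}\label{eq:ders}
\partial_{ij}\cE=V_j^\top X_i+X_j^\top V_i,\qquad\partial_{ij}X_l\approx t^{-1}(\delta_{li}V_j+\delta_{lj}V_i),\qquad\partial_{ij}Q_i\approx0,
\end{equation}
and $X$ is affine in $D$.

\begin{lemma}\label{lem:ibp}
Let $\zeta\in\{V,X\}$, and let $f$ be $1$, an entry of $X_i$, or an entry of $Q_i+\Gamma/2$. Then
\[
\langle f\,(D\zeta)_i\rangle\approx\sum_js^0_{ij}\big\langle\partial_{ij}(f\zeta_j)-f\zeta_j(V_j^\top X_i+X_j^\top V_i)\big\rangle .
\]
\end{lemma}

\begin{proof}
For $i\ne j$ we have $\partial_{ij}\log\pi=-\partial_{ij}\cE+\Upsilon_{ij}$, where $\Upsilon=\pi_D(XV^\top+VX^\top)$ depends only on $D$. For regular $D$, the linear case of \eqref{eq:single} gives $\|\Upsilon\|_\op\lesssim1$, so $\sum_j\Upsilon_{ij}^2\lesssim1$. The derivatives of $\Upsilon_{ij}$ are polynomials in $\pi_D$-moments of derivatives of $\cE$, and so are $\lesssim1$.

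Let $D^x$ be $D$ with its $(i,j)$ entry set to $x$, and let $g(x)=(f\zeta_j\pi)(D^x,V)$. If $\kappa_r$ are the cumulants of $h=D_{ij}$, then
\[
\E_h\,hg(h)=\kappa_1\E_hg(h)+\kappa_2\E_hg'(h)+\tfrac12\kappa_3\E_hg''(h)+\int g'''\dd\varkappa ,
\]
where $\varkappa$ is a signed measure of mass $O(N^{-2})$ on $|x|\le N^{-1/2}t^{-1}$. Up to negligible truncation errors, $\kappa_1=0$ and $\kappa_2=s^0_{ij}$. We average over the other entries, divide by $\rho(V)$ and sum over $j$.

\emph{The remainder.} Suppose that all $D^{x'}$ are regular and that $\max_l\|\xi_l\|\lesssim1$ at $(D^x,V)$. Then the first three derivatives of $\log\pi$ are $\lesssim1$ for all $x'$, so $g'''(x)\lesssim\pi(D^x,V)\le2\pi(D,V)$. This case contributes $\lesssim N^{-1}$ in total. By Proposition \ref{prop:apriori} applied to $D^x$, the complementary case contributes $O(N^{-A})$ in $L^1(\sigma)$, for every $A$. After division by $\rho$ it is negligible w.o.p., by Markov's inequality.

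\emph{The second cumulant.} The index $j=i$ contributes $\approx0$, here and in the next step. The other indices give the right side of the lemma, plus $\langle f\sum_js^0_{ij}\Upsilon_{ij}\zeta_j\rangle$. The weights in this last sum have norm $\lesssim N^{-1}$, so it is $\approx0$ by \eqref{eq:single}.

\emph{The third cumulant.} Here $\kappa_3=O(N^{-3/2})$. If $f$ is an entry of $Q_i+\Gamma/2$, every term of $g''/\pi$ contains $f$ or $\partial_{ij}f$ and is $\lesssim N^{-1/2}$, which suffices. Otherwise \eqref{eq:ders} shows that, up to an error $\lesssim N^{-1}$, $g''/\pi$ is a sum of boundedly many terms
\[
(\text{monomial in }\xi_i)\times(\text{function of $D$ that is}\lesssim1)\times(\text{monomial of degree at most 3 in }\xi_j).
\]
In each term, either the last monomial has odd degree or the middle factor contains $\Upsilon_{ij}$. Indeed $f\zeta_j$ is odd in $\xi_j$, and both $\partial_{ij}$ acting on $X_i,X_j$ and multiplication by $\partial_{ij}\cE$ reverse this parity. In the first case \eqref{eq:single} bounds the weighted sum over $j$ by $\lesssim N^{-3/2}\sqrt N$. In the second case Cauchy--Schwarz gives the same bound.
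\end{proof}

Let $\nabla$ denote the gradient on $\St\subset\R^{N\times p}$. The normal space at $V$ consists of the matrices $VA$ with $A$ symmetric.

\begin{proposition}\label{prop:score}
W.o.p.\ under $\rho\sigma$, we have $\|\nabla\log\rho-\nabla\cH\|\lesssim N^{-1/2}$.
\end{proposition}

\begin{proof}
The matrix $\bar Q=V^\top X/N=(\bar B-\Gamma)/t$ is symmetric, and $(DV)_i=tX_i+(t\bar Q+\Gamma)V_i$. Lemma \ref{lem:ibp} with $\zeta=V$, together with \eqref{eq:profile}, gives
\begin{equation}\label{eq:SD}
\big\langle f\,(P_iX_i+(Q_i+\Gamma)V_i)\big\rangle\approx\sum_js^0_{ij}V_j\langle\partial_{ij}f\rangle .
\end{equation}
Write $P_i=I+\omega_i$ and $A_i=P_i^{-1}(\langle Q_i\rangle+\Gamma)=\Gamma/2+y_i$. Then $\omega_i,y_i\lesssim N^{-1/2}$ and
\begin{equation}\label{eq:Qy}
\langle Q_i\rangle\approx-\Gamma/2+y_i+\omega_i\Gamma/2 .
\end{equation}
Taking $f=1$ in \eqref{eq:SD} gives $\langle X_i\rangle\approx-A_iV_i$. Taking an entry of $Q_i+\Gamma/2$ shows that all conditional covariances between $Q_i$ and $X_i$ are $\approx0$. When $f$ runs over the entries of $X_i$, the right sides of \eqref{eq:SD} form the matrix $t^{-1}P_i-I$, up to $\approx$. Hence
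\[
\langle X_iX_i^\top\rangle\approx t^{-1}I-P_i^{-1}+A_iV_iV_i^\top A_i^\top .
\]

By \eqref{eq:Qy}, each entry of $y_j$ is $\approx$ the conditional expectation of a combination of sums $\sum_ls_{jl}\mathring P(\xi_l)$ with $\deg P=2$. So \eqref{eq:multi} with $m=2$ gives $\sum_js_{ij}(V_jV_j^\top-I)_{ab}(y_j)_{cd}\approx0$. We insert the moments of $X_j$ into the definitions of $Q_i$ and $R_i$, and write $(Sy)_i=\sum_js_{ij}y_j$. This gives
\begin{align}
\langle Q_i\rangle&\approx-\Gamma/2-\omega_i\Gamma/2-(Sy^\top)_i,\label{eq:Q}\\
\langle R_i\rangle&\approx(t^{-1}-1)I+\tfrac14\Gamma P_i\Gamma+(S\omega)_i+\tfrac12(Sy)_i\Gamma+\tfrac12\Gamma(Sy^\top)_i.\label{eq:R}
\end{align}
Comparing \eqref{eq:Qy} and \eqref{eq:Q} yields $y+Sy^\top\approx-\omega\Gamma$. Since $\sum_i\omega_i=0$, the average of $y_i$ over $i$ has symmetric part $\approx0$. By \eqref{eq:Qy} this average is also $\approx\langle\bar Q\rangle+\Gamma/2$, which is symmetric. So the average is $\approx0$, and we may replace $S$ by $\So$. As $(I-\So^2)^{-1}$ is bounded on $\ell^\infty$, the vectors $y^{ab}=((y_i)_{ab})_i$ satisfy
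\begin{equation}\label{eq:y}
y^{ab}\approx-\frac{E_b-E_a\So}{I-\So^2}\,\omega^{ab},\qquad\omega^{ab}=\So(v_av_b).
\end{equation}

By \eqref{eq:energy}, the Euclidean gradient of $\cE$ in $V$ is $DX-X\bar B$ plus a normal vector. So $\nabla\log\rho$ is the tangential part of $\langle X\bar B-DX\rangle$. We apply Lemma \ref{lem:ibp} with $\zeta=X$ and $f=1$. Modulo normal vectors, the $i$th row of this matrix is
\[
\approx\langle(Q_i^\top+\Gamma)X_i+R_iV_i\rangle\approx\big(\langle R_i\rangle-A_i^\top P_iA_i\big)V_i .
\]
By \eqref{eq:R}, and again modulo a normal vector, this is
\[
\approx\Big[S\omega-\tfrac12\Gamma(y-Sy^\top)-\tfrac12(y^\top-Sy)\Gamma\Big]_iV_i .
\]
By \eqref{eq:y} and \eqref{eq:mehler}, the $(a,b)$ entry of the bracket is
\[
\approx\Big(\So+\frac{E_aE_b(I+\So^2)-(E_a^2+E_b^2)\So}{I-\So^2}\Big)\So(v_av_b)=K_{ab}(v_av_b).
\]
On the other hand, $\partial\cH/\partial v_a=\sum_bv_b\,K_{ab}(v_av_b)$. The error is $\lesssim N^{-1}$ in each entry, hence $\lesssim N^{-1/2}$ in norm.
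\end{proof}

\subsection{Comparison with the limiting measure}

For $s\in[0,1]$ put
\[
M_{ab}(s)=\tfrac14K_{ab}(I-sK_{ab})^{-1},\qquad w^{ab}=v_av_b-\delta_{ab}\mathbf 1,\qquad\phi_s=\frac14\sum_{a,b}\langle w^{ab},M_{ab}(s)w^{ab}\rangle ,
\]
and $f_s=\prod_{a\le b}\det(I-sK_{ab})^{1/2}e^{s\cH}$. By \eqref{eq:mehler}, $c\le I-sK_{ab}\le C$. Each $M_{ab}(s)$, including $K_{ab}/4$, has the form $\alpha\So+\So g(\So)\So$ with $\alpha$ and $g$ bounded. It therefore annihilates $\mathbf 1$ and has entries $O(1/N)$. In particular the determinants are of order one.

We call $V\in\R^{N\times p}$ \emph{$L$-typical} if, for all $M,M'$ among the $M_{ab}(s)$ and all $w,w',w''$ among the $w^{ab}$,
\begin{gather*}
\|V\|_\infty+|\langle w,Mw'\rangle|\le L,\qquad\|Mw\|_\infty+\Big|\sum_iM_{ii}w_i\Big|+|\langle w,(Mw')(M'w'')\rangle|\le LN^{-1/2},\\
\|M(w\,M'w')\|_\infty\le LN^{-1},\qquad\|M\diag(w)M'\|_\infty\le LN^{-3/2}.
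\end{gather*}
Below $2\le L\le N^c$ for a small $c>0$.

\begin{lemma}\label{lem:typical}
If $V$ is $L$-typical and $\|V'-V\|_\infty\le LN^{-1/2}$, then $V'$ is $L^C$-typical. Under $\sigma$, $V$ is $L$-typical with probability at least $1-N^Ce^{-L^c}$. Under $\rho\sigma$, it is $t^{-C}$-typical w.o.p.
\end{lemma}

\begin{proof}
The vectors $w^{ab}$ change by at most $L^CN^{-1/2}$ in each entry, and the first claim follows by multilinear expansion. Every quantity in the definition is a multiple of \eqref{eq:single} or \eqref{eq:multi}. So Proposition \ref{prop:apriori} and a polynomial net in $s$ give the last claim. Lemma \ref{lem:gauss} gives the second claim for $\cG$. The first claim transfers it to $\cG(\cG^\top\cG/N)^{-1/2}$, which has law $\sigma$.
\end{proof}

Let $\Phi_s$ be the flow on $\St$ of the time-dependent vector field $\nabla\phi_s$, with $\Phi_0=\mathrm{id}$. Let $\tilde\mu=\tilde f\sigma$ be the image of $\sigma$ under $\Phi_1$.

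\begin{proposition}\label{prop:transport}
The maps $\Phi_s$ and $\Phi_s^{-1}$ are $C$-Lipschitz. If a trajectory contains an $L$-typical point, then its diameter for $\|\cdot\|_\infty$ is at most $L^CN^{-1/2}$, and at its endpoint
\begin{equation}\label{eq:transport}
|\log(\tilde f/f_1)|+\|\nabla\log(\tilde f/f_1)\|\le L^CN^{-1/2}.
\end{equation}
The left side is at most $N^C$ everywhere. Moreover $\TV(\mu,\tilde\mu)\le N^{-1/3}$, and $\cZ\prod_{a\le b}\det(I-K_{ab})^{1/2}\to1$.
\end{proposition}

\begin{proof}
On the ball $\|V\|^2\le pN$ we have $\|Mw\|_\infty\le C$ and $\|\diag(v_a)M\diag(v_b)\|\le C$. So the Euclidean Hessian of $\phi_s$ is bounded there. If $\partial\phi_s$ is the Euclidean gradient, then $\nabla\phi_s=\partial\phi_s-V\,\mathrm{sym}(V^\top\partial\phi_s)/N$. This is $C$-Lipschitz on the ball, which proves the first claim.

At an $L$-typical point, $\|\nabla\phi_s\|\le CL$ for all $s$. By Gronwall's lemma, the trajectory through it has Euclidean diameter at most $CL$. Hence $\|Mw\|_\infty\le CLN^{-1/2}$ along the trajectory, and the rows satisfy $\|\dot V_i\|\le CLN^{-1/2}\|V_i\|$. This bounds the diameter for $\|\cdot\|_\infty$, and it shows that the whole trajectory is $L^C$-typical.

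Let $\Delta$ be the Laplace--Beltrami operator of $\St$, and set
\[
\epsilon_s=\partial_s\log f_s+\Delta\phi_s+s\langle\nabla\cH,\nabla\phi_s\rangle .
\]
Liouville's formula gives $\log(f_1/\tilde f)(\Phi_1V)=\int_0^1\epsilon_s(\Phi_sV)\dd s$. Now $\Delta\phi$ equals the Euclidean Laplacian, minus the trace of the Hessian on the normal space, minus $(1-\frac{p+1}{2N})\langle V,\partial\phi\rangle$. A direct computation gives
\begin{align*}
\Delta\phi_s&=2\sum_{a\le b}\Tr M_{ab}-4\phi_s+\sum_{a\le b}\sum_i(M_{ab})_{ii}(w^{aa}_i+w_i^{bb})+\frac{r_1}N,\\
\langle\nabla\cH,\nabla\phi_s\rangle&=\sum_{a,b}\langle K_{ab}w^{ab},M_{ab}w^{ab}\rangle+\sum_{a,b,c}\langle w^{bc},(K_{ab}w^{ab})(M_{ac}w^{ac})\rangle+\frac{r_2}N .
\end{align*}
Here $r_1,r_2$ are polynomials of degree at most two, with bounded coefficients, in the quantities $\langle w,Mw'\rangle$. Since $4(I-sK_{ab})M_{ab}=K_{ab}$, the leading terms cancel against $\partial_s\log f_s=\cH-2\sum_{a\le b}\Tr M_{ab}$. At typical points, each remaining term and its gradient are at most $L^CN^{-1/2}$. They are polynomially bounded everywhere. This proves \eqref{eq:transport} and the global bound.

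Now take $L$ to be a small power of $N$. By Lemma \ref{lem:typical}, the atypical points have mass $O(N^{-A})$ under both $\tilde\mu$ and $f_1\mathbf 1_\Omega\sigma$. Taking instead $L=(\log N)^{c\log\log N}$ shows that $\tilde\mu(\Omega^c)=O(N^{-A})$. The last two claims follow from \eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisible}]
Proposition \ref{prop:quenched} gives $\TV(V(H),\rho\sigma)\lesssim N^{-1/24}$. Haar measure on $SO(N)$ satisfies a logarithmic Sobolev inequality with constant $C/N$ \cite[Section 4.4]{AGZ}. Hence $\sigma$ and its Lipschitz image $\tilde\mu$ satisfy one with constant $C$. By Pinsker's inequality,
\[
\TV(\rho\sigma,\tilde\mu)^2\le C\int\|\nabla\log\rho-\nabla\log\tilde f\|^2\rho\,\dd\sigma .
\]
Since $\nabla\log f_1=\nabla\cH$, the right side is $\lesssim N^{-1}$ by Proposition \ref{prop:score}, Lemma \ref{lem:typical} and \eqref{eq:transport}. Proposition \ref{prop:transport} lets us replace $\tilde\mu$ by $\mu$.
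\end{proof}

We record one more consequence. The matrix $\Phi_1(\cG(\cG^\top\cG/N)^{-1/2})$ has law $\tilde\mu$. So $V_\mu$ and $\cG$ can be coupled in such a way that
\begin{equation}\label{eq:coupling}
\Pb\big(\|V_\mu-\cG\|_\infty>N^{-1/3}\big)\le2N^{-1/3}.
\end{equation}

\section{Proof of main results}\label{sec:proofs}

\subsection{Smooth generalized Wigner matrices}

We use the reverse heat flow in the following form, taken from \cite[Lemma 4.1]{Bou} and \cite[Section 3.3]{BL26}.

\begin{lemma}\label{lem:reverse}
Let $W$ be smooth, $t=N^{-\theta}$ with $\theta\in(0,1)$, and $A>0$. There is a generalized Wigner matrix $H_0$ such that
\begin{equation}\label{eq:Wprime}
W'=(1+t/N)^{-1/2}\big(\sqrt{1-t}\,H_0+\sqrt t\,G\big)
\end{equation}
satisfies $\TV(W,W')\le CN^{-A}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $A=4$. By Cauchy--Schwarz, the variances of $W$ and $W'$ agree up to $O(N^{-2})$, which gives \eqref{eq:profile}. Apply Theorem \ref{thm:divisible} with $\theta$ small.
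\end{proof}

\subsection{Arbitrary generalized Wigner matrices}

Fix $\theta$ so small that the bound of Theorem \ref{thm:divisible} is at most $N^{-1/25}$. By \cite[Lemma 16.2]{EY} there is a generalized Wigner matrix $W'$ of the form \eqref{eq:Wprime}, with uniformly subexponential entries, whose first three moments equal those of $W$ and whose fourth moments differ from them by $O(tN^{-2})$. We compare $V(W)$ with $V(W')$.

In this subsection $\delta>0$ is chosen last. We now write $x\lesssim y$ if $|x|\le N^{C\delta}y$, where $C$ may depend on the orders of the derivatives involved but not on $\delta$. Only boundedly many orders will be used. Let
\[
L=N^{\mathfrak c},\qquad m=\lceil L^{60p}\rceil\le N^{1/100}.
\]
An \emph{admissible} matrix $H$ has independent entries $h_e$, indexed by unordered pairs $e=\{i,j\}$. Each is distributed as the entry of $W$ or of $W'$ conditioned on $|h_e|\le N^{-1/2+\delta}$, except that boundedly many may be \emph{frozen} at constants in this range. We write $\partial_e$ for the derivative in $h_e$, $E_e=\partial_eH$, and $\partial^\alpha$ for products of such derivatives.

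Let $\cO$ be the set of matrices with entries in this range that satisfy the conclusions of Lemma \ref{lem:input}(i). Set
\[
R_a=\sum_{l\ne k_a}\frac{u_lu_l^\top}{\lambda_l-\lambda_{k_a}},\qquad\cQ=N^{-2-4\delta}\sum_a\Tr R_a^2 ,
\]
with $\cQ=\infty$ if some $\lambda_{k_a}$ is not simple. On $\cO\cap\{\cQ\le4\}$, the resolvent bound gives $v_a(i)\lesssim1$ and $N^{1-n}(R_a^n)_{ij}\lesssim1$ for $n\geq1$. With $\Pi_a=v_av_a^\top/N$, perturbation theory gives
\[
\partial_e\lambda_{k_a}=\Tr\Pi_aE_e,\quad\partial_ev_a=-R_aE_ev_a,\quad\partial_eR_a=-R_a(E_e-\partial_e\lambda_{k_a})R_a+R_a^2E_e\Pi_a+\Pi_aE_eR_a^2 .
\]
By induction, all derivatives of $\lambda_{k_a}$, $v_a(i)$ and $\cQ$ are $\lesssim1$ on this set.

Call a smooth function $F(H)$ \emph{tame} if it vanishes on $\{\cQ\ge2\}$, and if it and each of its derivatives are polynomially bounded and are $\lesssim1$ on $\cO$. Let $\chi_0$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Then $\chi=\chi_0(\cQ)$ is tame.

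For $\varsigma\in\{L^{-3},L^{-9}\}$ and $a\le p$, say that row $i$ has \emph{type} $(\varsigma,a)$ if $V_i/\varsigma$ is within $1/(5p)$ of $\pm e_a$. We call the row \emph{small} if $\varsigma=L^{-3}$ and \emph{tiny} if $\varsigma=L^{-9}$. Let $\omega_a:\R^p\to[0,1]$ be smooth, even in each coordinate, equal to $1$ near $\pm e_a$, and supported within $1/(10p)$ of these points. Set
\[
\psi(V)=\prod_{\varsigma,a}(1-\chi_0)\Big(L^{-50}\sum_{i\le m}\omega_a(V_i/\varsigma)\Big).
\]
Finally fix a Borel set $\mathcal U\subset\R^{N\times p}$. Let $\varphi(V)$ be the average of $\Pb(V+\cG/L\in\mathcal U)$ over the signs of the columns of $V$. Its $r$th derivative has operator norm at most $C_rL^r$. Our test function is
\[
f(H)=(\varphi\psi)(V(H)),
\]
and all estimates are uniform in $\mathcal U$.

\begin{proposition}\label{prop:derivative}
For admissible $H$, tame $F$ and fixed $|\alpha|$, we have $\E[F\partial^\alpha f]\lesssim1$.
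\end{proposition}

Pointwise, each derivative of $f$ costs $\sqrt NL$. We first reduce this cost to $\sqrt N/L$ in expectation, and then show that such a bound improves itself. The first step rests on a linear model.

Let $I$ be an index set, and let $Z=(Z_{ij})_{i,j\in I}$ be the corresponding block of $\sqrt NH$. Let $V\in\R^{I\times p}$ be deterministic, with entries $\lesssim1$ and at least $L^{50}$ rows of each type. Let $\cC$ be the class of smooth functions $h$ on $\R^{I\times p}$ with $\partial^\gamma h\lesssim L^{|\gamma|}$ for all $\gamma$. Write $\nabla_i$ for the gradient in row $i$, and
\[
\zeta_{ij}=V_i\cdot\nabla_j+V_j\cdot\nabla_i .
\]
Differentiating $h(ZV)$ in $Z_{ij}$ amounts to applying $\zeta_{ij}$, up to a factor $\frac12$ on the diagonal that we suppress.

\begin{lemma}\label{lem:linear}
Let $J_0\subset I$ be a set of bounded size containing the indices of $\alpha$ and of the frozen entries of $Z$. For $h\in\cC$, the expectation of $(\zeta^\alpha h)(ZV)$ given $(Z_{ij})_{i,j\in J_0}$ is $\lesssim L^{-|\alpha|}$.
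\end{lemma}

\begin{proof}
Choose $J_0\subset J_1\subset\dots\subset J_{7|\alpha|}$ so that each $J_q\setminus J_{q-1}$ consists of $n=\lceil L^{40}\rceil$ rows of each type. Any $x\in\R^p$ is a combination of the rows of size $\varsigma$ in $J_q\setminus J_{q-1}$, with coefficients at most $2\|x\|/(n\varsigma)$.

Call the entries in $J_q^2\setminus J_{q-1}^2$ \emph{layer $q$}, and let $Z^{(q)}$ be the part of $Z$ in this layer. Set $\cA_qh(y)=\E h(y+Z^{(q)}V)$. These operators are convolutions, so they preserve $\cC$ and commute with derivatives and with each other. Write $\mathcal D\preceq\kappa$ if the operator $\mathcal D$ maps $\cC$ into $\kappa\cC$.

For an entry that is not frozen, $\E g'(Z_e)=\E[(Z_e-\E Z_e)g(Z_e)]/\mathrm{Var}\,Z_e+\int g''\dd\varkappa$, where $\varkappa$ has bounded mass. For coefficients $c_e$ on layer $q$, independence therefore gives
\begin{equation}\label{eq:rule}
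\cA_q\sum_ec_e\zeta_e=\mathcal B+\sum_ec_e\mathcal B_e\zeta_e^2 ,
\end{equation}
where $\mathcal B$ and $\mathcal B_e$ are convolutions with signed measures of mass $O(\|c\|)$ and $O(1)$. We apply this three times.

First let $b\in J_q$ be tiny and let $x$ be a unit vector. Write $x=\sum c_lV_l$ over the small rows of $J_{q+1}\setminus J_q$, so that $\sum|c_l|\lesssim L^3$ and $\|c\|\lesssim L^{-17}$. Then
\[
x\cdot\nabla_b=\sum_lc_l\zeta_{lb}-\sum_lc_lV_b\cdot\nabla_l .
\]
The last sum is $\preceq L^{-5}$, and $\zeta_{lb}\preceq L^{-2}$. So \eqref{eq:rule} gives $\cA_{q+1}\nabla_b\preceq L^{-1}$.

This bound holds for later layers as well, so $\cA_{q+2}\zeta_{lb}\preceq L^{-4}$ and $\cA_{q+3}\zeta_{lb}\preceq L^{-4}$. A second use of \eqref{eq:rule} gives
\[
\cA_{q+1}\cA_{q+2}\cA_{q+3}\nabla_b\preceq L^{-5}.
\]

Finally let $i,j\in J_0$. Write $V_i=\sum c_bV_b$ and $V_j=\sum c_b'V_b$ over the tiny rows of $J_{q+1}\setminus J_q$. The coefficients have $\ell^1$ norm $\lesssim L^9$ and Euclidean norm $\lesssim L^{-11}$, and
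\[
\zeta_{ij}=\sum_bc_b\zeta_{bj}+\sum_bc'_b\zeta_{ib}-\sum_{b,b'}c_bc'_{b'}\zeta_{bb'} .
\]
After averaging over three further layers, $\zeta_{bj},\zeta_{ib}\preceq L^{-5}$ and $\zeta_{bb'}\preceq L^{-14}$. By \eqref{eq:rule},
\[
\cA_{q+1}\cdots\cA_{q+7}\,\zeta_{ij}\preceq L^{-11}+L^{9-10}+L^{18-28}\lesssim L^{-1}.
\]
We use seven new layers for each factor of $\zeta^\alpha$.
\end{proof}

\begin{lemma}\label{lem:weak}
For admissible $H$, tame $F$ and fixed $|\alpha|$, we have $\E[F\partial^\alpha f]\lesssim(\sqrt N/L)^{|\alpha|}$.
\end{lemma}

\begin{proof}
Let $I$ consist of $1,\dots,m$ and the indices of $\alpha$. Condition on the entries outside $I\times I$, and regard everything as a function of $Z$ in the cube $|Z_e|\le N^\delta$. By Lemma \ref{lem:input}, we may assume that $H\in\cO$ on the whole cube. We may also assume that $F\partial^\alpha f$ does not vanish identically there.

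Across the cube, eigenvalues vary by $\lesssim m^2N^{-3/2}$, so $\cQ\le4$ throughout. The entries of $V(Z)$, with continuously chosen signs, then vary by $\lesssim m^2N^{-1/2}$. So the restriction $V^0$ of $V(0)$ to $I$ has at least $L^{50}$ rows of each type.

The linear part of $V(Z)$ depends only on $ZV^0$:
\[
V(Z)=V(0)+\mathcal L(ZV^0)+\mathcal R(Z),\qquad(\mathcal Ly)_a=-N^{-1/2}R_a(0)y_a .
\]
Since $\|R_ae_i\|\lesssim\sqrt N$, the map $\mathcal L$ sends coordinate vectors to vectors of norm $\lesssim1$. Since $\|\partial_Z^\beta V\|\lesssim N^{(1-|\beta|)/2}$, we have $\|\partial_Z^\beta\mathcal R\|\lesssim N^{-|\beta|/4}$ for all $|\beta|\ge1$. Thus $f=\hat f(ZV^0,Z)$, where
\[
\hat f(y,Z)=\varphi\big(V(0)+\mathcal Ly+\mathcal R(Z)\big)\,\psi(V(Z))\quad\text{satisfies}\quad\partial_y^\gamma\partial_Z^\beta\hat f\lesssim L^{|\gamma|}N^{-|\beta|/5}.
\]

By the chain rule, $N^{-|\alpha|/2}F\partial^\alpha f$ is a sum of terms $\zeta^{\alpha_1}(F\partial_Z^{\alpha_2}\hat f)(ZV^0,Z)$ with $\alpha_1+\alpha_2=\alpha$. Expand $F\partial_Z^{\alpha_2}\hat f$ in the variable $Z$ around $0$, up to degree $|\alpha|-1$. The remainder contributes $\lesssim(Lm^2N^{-1/5})^{|\alpha|}\le L^{-|\alpha|}$. There are $O(m^{2d})$ monomials of degree $d$, and their coefficients are functions of $y$ in $N^{-(|\alpha_2|+d)/5}\cC$. We apply Lemma \ref{lem:linear} to each, including the indices of the monomial in $J_0$. The total is $\lesssim L^{-|\alpha_1|}N^{-|\alpha_2|/5}\le L^{-|\alpha|}$.
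\end{proof}

The self-improvement uses that $f$ depends on $H$ only through $V$. This lets us spread a derivative in one entry over many entries.

\begin{lemma}\label{lem:spread}
Fix an entry $e_0$. Let $\varpi_e=N^{-1}$ if $e$ meets $e_0$, and $\varpi_e=N^{-2}$ otherwise. There are smooth functions $c_e(H)$ on $\{\cQ<\infty\}$ with $\partial_{e_0}f=\sum_ec_e\partial_ef$. For tame $F$, the functions $F\partial^\beta c_e/\varpi_e$ and $F\sum_ec_eh_e/s_e$ are tame.
\end{lemma}

\begin{proof}
For $Y\in\R^{N\times p}$, let $c(Y)$ be the symmetric matrix with entries $s_{ij}(Y_i\cdot V_j+Y_j\cdot V_i)$, and let $\cS Y=c(Y)V$. The operator $\cS$ is symmetric and annihilates $\{VA:A^\top=-A\}$. Let $\Pi_0$ be the orthogonal projection on this space. On its complement $V^\top Y$ is symmetric, so
\[
\langle Y,\cS Y\rangle\ge\frac{c_0}{2N}\|YV^\top+VY^\top\|^2\ge c_0\|Y\|^2 .
\]
Let $Y=(\cS+\Pi_0)^{-1}E_{e_0}V$ and $c=c(Y)$. Then $cV=E_{e_0}V$. The derivative of $V$ in a direction $E$ depends only on $EV$, so $\partial_{e_0}f=\sum c_e\partial_ef$.

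Write $\cS+\Pi_0=\mathcal P+\mathcal K$, where $\mathcal P$ is block diagonal with blocks $\sum_js_{ij}V_jV_j^\top\ge c_0$. On $\cO$ the entries of $\mathcal K$ are $\lesssim1/N$. The identity
\[
(\mathcal P+\mathcal K)^{-1}=\mathcal P^{-1}-\mathcal P^{-1}\mathcal K\mathcal P^{-1}+\mathcal P^{-1}\mathcal K(\mathcal P+\mathcal K)^{-1}\mathcal K\mathcal P^{-1}
\]
shows that the $(i,j)$ block of the inverse is $\lesssim\delta_{ij}+1/N$. This type of bound is stable under products, and on $\cO\cap\{\cQ\le4\}$ it holds for all derivatives of $\cS+\Pi_0$. So it holds for all derivatives of the inverse. Hence $\partial^\beta Y_i\lesssim\mathbf 1_{i\in e_0}+1/N$, which gives the claim on $c_e$.

Finally, $HV=V\Lambda$ with $\Lambda=\diag(\lambda_{k_a})$, and therefore
\[
\sum_e\frac{c_eh_e}{s_e}=\sum_iY_i\cdot(\Lambda+h_{ii})V_i .
\]
This and all its derivatives are $\lesssim1$ on the same set. Polynomial bounds off $\cO$ follow from $\cS+\Pi_0\ge c_0$.
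\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:derivative}]
We show by induction on $n$ that, for all admissible $H$, tame $F$ and $|\alpha|=r$,
\[
\E[F\partial^\alpha f]\lesssim A_{n,r}:=1+L^{-n}(\sqrt N/L)^r .
\]
The case $n=0$ is Lemma \ref{lem:weak}, and the case $r=0$ is trivial. Assume the bound for $n$. Write $\partial^\alpha=\partial^{\alpha'}\partial_{e_0}$ and $g=\partial^{\alpha'}f$. By Lemma \ref{lem:spread}, the Leibniz rule and $\sum\varpi_e\le C$,
\[
\E[F\partial^\alpha f]-\sum_e\E[\partial_e(Fc_eg)]\lesssim A_{n,r-1}.
\]
The frozen entries contribute $\lesssim A_{n,r}/N$ to the sum. For every other entry, Taylor's formula gives, up to a negligible truncation error,
\[
\Big|\E[\partial_e(Fc_eg)]-\frac1{s_e}\E[h_eFc_eg]\Big|\le\frac C{\sqrt N}\sup_x\big|\E[\partial_e^2(Fc_eg)\mid h_e=x]\big|\lesssim\frac{\varpi_eA_{n,r+1}}{\sqrt N}.
\]
Here we used the induction hypothesis with one more frozen entry. The sum of $h_eFc_e/s_e$ over these entries is tame, so the main terms add up to $\lesssim A_{n,r-1}$. Altogether,
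\[
\E[F\partial^\alpha f]\lesssim A_{n,r-1}+N^{-1}A_{n,r}+N^{-1/2}A_{n,r+1}\le3A_{n+1,r}.
\]
Taking $n\ge r/\mathfrak c$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Proposition \ref{prop:derivative}, the function $x\mapsto\E[\chi f\mid h_e=x]$ and its first five derivatives are $\lesssim1$ for every admissible matrix. Replacing the entries of $W$ by those of $W'$ one at a time gives
\[
\E(\chi f)(W)-\E(\chi f)(W')\lesssim N^2(tN^{-2}+N^{-5/2}).
\]
We now fix $\delta$ so small that this difference is at most $N^{-\theta/2}$.

The level repulsion estimate \cite[Proposition 5.7]{BL22} applies to generalized Wigner matrices with subexponential entries. For small $\delta$ it gives $\Pb(\lambda_{k+1}-\lambda_k<N^{-1-\delta})\le N^{-c}$, uniformly in $k$. On $\cO$, an interval of length $1/N$ contains $O(N^\delta)$ eigenvalues. Hence $\chi(W')=1$ with probability $1-O(N^{-c})$.

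For $\cG$, each sum in the definition of $\psi$ has independent terms and mean at least $cmL^{-9p}\ge cL^{51}$. By Chernoff's bound, \eqref{eq:coupling} and Theorem \ref{thm:divisible}, we have $\psi(V(W'))=1$ with probability $1-O(N^{-1/25})$. Therefore
\[
\E\varphi(V(W))\ge\E(\chi f)(W)\ge\E\varphi(V(W'))-CN^{-c}\ge\E\varphi(V_\mu)-C'N^{-c}.
\]
The laws of $V(W)$ and $V_\mu$ are invariant under changes of column signs. So the two expectations at the ends are the probabilities that $V(W)+\cG/L$ and $V_\mu+\cG/L$ lie in $\mathcal U$. Since $\mathcal U$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Properties of the limiting measure}

Corollary \ref{cor:coupling} follows from Theorem \ref{thm:general}, \eqref{eq:coupling}, and the fact that $\|\cG\|_\infty\le\log N$ w.o.p. By Theorem \ref{thm:smooth}, it suffices to prove the other two corollaries for $\mu$.

We realize $\sigma$ as the law of $V=\cG(\cG^\top\cG/N)^{-1/2}$. The function $T\mapsto\cH(\cG T)$ on $p\times p$ matrices is a polynomial whose coefficients are tight, by Lemma \ref{lem:gauss}. Hence
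\begin{equation}\label{eq:stable}
\cH(\cG T)-\cH(\cG)\to0\ \text{ in probability, whenever }T\to I\text{ in probability.}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:haar}]
By \eqref{eq:stable}, $\cH$ is tight under $\sigma$. The quantities $\|\partial\cH(V)\|$ and $\int_0^1\|\partial\phi_s(V)\|\dd s$ are also tight, because the vectors $v_a\,Mw^{bc}$ formed from $\cG$ have bounded second moment. By Gronwall's lemma, $\|\Phi_1V-V\|$ is tight. Since $\cH$ has a bounded Hessian, it is tight under $\tilde\mu$, and hence under $\mu$. The log-likelihood ratio is thus tight under both measures, which is mutual contiguity.

It follows that $\TV(\mu,\sigma)\to0$ if and only if $\cH(\cG)-\log\cZ\to0$ in probability. Let $\mathsf k=\sum_{a\le b}\Tr K_{ab}^2$. A direct computation and Proposition \ref{prop:transport} give
\[
\E\cH(\cG)=\tfrac12\sum_{a\le b}\Tr K_{ab}=\log\cZ+O(\mathsf k)+o(1),\qquad\mathrm{Var}\,\cH(\cG)=\tfrac12\mathsf k+O(N^{-1}).
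\]
For Gaussian polynomials of bounded degree, convergence to zero in probability and in $L^2$ are equivalent. This proves the criterion.

Finally $\|K_{ab}\|\le C\|\So\|$. If $|E_a|\ge\frac12$, then $s+E_a^2\frac{1-s}{1+s}\ge c$ on $(-1,1)$, and so $\|K_{aa}\|\ge c\|\So\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DF}]
The statement holds for $\sigma$ by \cite{JM,Ste}. By contiguity, the density of $\mu$ with respect to $\sigma$ is uniformly integrable. It is therefore enough to show that, under $\sigma$, $\cH(V)$ is close in probability to a variable independent of $O^\top V$.

Let $\Pi=OO^\top$ and $\cG'=(I-\Pi)\cG+\Pi\tilde\cG$, where $\tilde\cG$ is an independent copy of $\cG$. The function $\cH$ is even in each row. So distinct rows of $\partial\cH(\cG)$ are uncorrelated, and each has second moment $O(1/N)$. The Poincar\'e inequality gives
\[
\E(\cH(\cG)-\cH(\cG'))^2\le2\E\|\Pi\,\partial\cH(\cG)\|^2\le CR/N .
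\]

Write the polar decomposition $(I-\Pi)\cG=\sqrt{N-R}\,\Theta T$, so that $T-I$ is of order $N^{-1/2}$. The frame $\Theta$ is independent of $(T,\Pi\cG)$, which determines $O^\top V$. By \eqref{eq:stable}, $\cH(V)$ is close in probability to
\[
\cH(\cG'T^{-1})=\cH\big(\sqrt{N-R}\,\Theta+\Pi\tilde\cG T^{-1}\big).
\]
Given $\cG$, the laws of $\Pi\tilde\cG T^{-1}$ and $\Pi\tilde\cG$ are at total variation distance $O(\sqrt R\,\|T-I\|)$, which tends to zero in probability. So, outside an event of vanishing probability, we can replace $\Pi\tilde\cG T^{-1}$ by a matrix independent of $\cG$. The resulting variable is independent of $O^\top V$.
\end{proof}

\end{document}
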